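\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Hyperbolicity of minimizers on the line]{Lyapunov exponents and hyperbolicity of minimizers for randomly kicked conservation laws on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

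\begin{abstract}
We consider the inviscid Burgers equation, and more generally scalar conservation laws with uniformly convex flux, on the real line, driven by independent and spatially stationary random kicks. The characteristics are action-minimizing orbits of a random generalized standard map. We show that the Lyapunov exponents along them vanish only when the kick potential is constant. Under a non-degeneracy condition satisfied by smooth shot noise and by smoothed white noise, we prove that any two characteristics of a stationary solution approach each other exponentially fast in reverse time. This settles, for smooth kicks, the hyperbolicity problem for one-sided minimizers on the line. We also prove that there is exactly one stationary solution with each prescribed mean, for quadratic and non-quadratic fluxes alike.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
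\label{sec:introduction}

The long-time behavior of the randomly forced Burgers equation is governed by its one-sided minimizers, that is, by the characteristics that can be continued into the infinite past. On the circle, E, Khanin, Mazel and Sinai~\cite{EKMS} proved that these curves approach one another exponentially fast in reverse time. This property is called \emph{hyperbolicity}, and it underlies their description of the stationary solution and its shocks. For a shorter proof see~\cite{BoritchevKhanin}, and for higher-dimensional tori see~\cite{IturriagaKhanin,KhaninZhang}. All these works depend on compactness.

On the line, with a forcing that is stationary in space, less is known. For a forcing concentrated at Poisson points, minimizers coalesce in finite time~\cite{BCK}. For smooth kicks they never meet. In that setting Bakhtin~\cite{Bakhtin} constructed the minimizers and the stationary solutions, but obtained only a weak form of hyperbolicity: two minimizers with the same slope come close along some sequence of times. He left exponential convergence open. Bakhtin and Khanin~\cite{BakhtinKhanin} conjectured that hyperbolicity, together with existence and uniqueness of stationary solutions, holds for general convex Hamiltonians. In this paper we prove these statements on the line for kick forcing.

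A related problem is treated in the work of Del Magno, Lopes Dias and Gaiv\~ao~\cite{DLG} on generalized standard maps composed with independent random translations. They use Ledrappier's invariance principle~\cite{Ledrappier} (see also~\cite{AvilaViana}) to show that zero Lyapunov exponents force an invariant projective structure. The translations make this structure independent of the position, and it is then excluded by the presence of elliptic derivative matrices, unless the potential is constant. Their theorem concerns orbits that are typical for area, so it does not apply to minimizers, which form a null set. The two settings nevertheless resemble each other, in that a spatially stationary kick behaves as if it had been translated by a uniformly distributed amount.

Let $(F_n)_{n\in\Zz}$ be independent copies of a random function $F\colon\Rr\to\Rr$, and consider the equation
\begin{equation}\label{eq:pde}
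\partial_t u+\partial_x H(u)=\sum_{n\in\Zz}F_n'(x)\,\delta(t+n),\qquad x\in\Rr .
\end{equation}
The kicks are numbered so that $n\to+\infty$ is the remote past. The Burgers equation is the case $H(u)=u^2/2$. Set $L(s)=H^*(-s)$, where $H^*$ is the Legendre transform of $H$.

\begin{assumption}\label{as:one}
The flux $H$ is $C^3$, the derivative $H'''$ is bounded, and $\Lambda^{-1}\le H''\le\Lambda$ for some $\Lambda\geq1$; the same then holds for $L$. The process $F$ is stationary and $C^3$, and $\Ee\exp(\alpha\|F\|_{C^3([0,1])})<\infty$ for some $\alpha>0$.
\end{assumption}

Let $\Psi_n$ be a primitive of $u$ just before the kick $F_n$. With a suitable choice of additive constants, entropy solutions of~\eqref{eq:pde} are described by the Lax--Oleinik formula
\begin{equation}\label{eq:LO}
\Psi_n(x)=\min_{y\in\Rr}\bigl[L(y-x)+F_{n+1}(y)+\Psi_{n+1}(y)\bigr].
\end{equation}
We write $\psi_n=\Psi_n-\Psi_n(0)$.

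\begin{defn}\label{def:solution}
A \emph{stationary solution with mean $b$} is a sequence $(\Psi_n)_{n\in\Zz}$ of random continuous functions, possibly defined on an extension of the probability space, that satisfies~\eqref{eq:LO} and has the following properties:
\begin{enumerate}
\item the joint law of $(F_n,\psi_n)_{n\in\Zz}$ is invariant under the shift in $n$ and under the space shifts $(F_n,\psi_n)\mapsto(F_n(\cdot+t),\psi_n(\cdot+t)-\psi_n(t))$;
\item for every $n$, the family $(F_k)_{k\le n}$ is independent of the $\sigma$-algebra $\GG_n$ generated by $(F_k)_{k>n}$ and $(\psi_k)_{k\ge n}$;
\item $\psi_0(x)/x\to b$ almost surely as $|x|\to\infty$.
\end{enumerate}
A \emph{characteristic} starting at time $n$ is a sequence $(\gamma_k)_{k\ge n}$ such that, for every $k\ge n$, the minimum defining $\Psi_k(\gamma_k)$ is attained at $y=\gamma_{k+1}$.
\end{defn}

Put $\Delta_k\gamma=\gamma_{k+1}-\gamma_k$. Along a characteristic, the point $(\gamma_k,L'(\Delta_{k-1}\gamma))$ is sent to $(\gamma_{k+1},L'(\Delta_k\gamma))$ by the area-preserving map
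\[
\Phi_k(x,p)=\bigl(x+(L')^{-1}(p+F_k'(x)),\ p+F_k'(x)\bigr).
\]
For the Burgers equation, $\Phi_k$ is a generalized standard map. The first result is the analogue, for minimizing orbits, of the dichotomy in~\cite{DLG}.

\begin{theorem}\label{thm:exponents}
Suppose that Assumption~\ref{as:one} holds. Let $\gamma$ be the characteristic of a stationary solution with $\gamma_0=0$; it is almost surely unique. If $F$ is not almost surely constant in $x$, then there is $\lambda>0$, depending only on $\Lambda$ and on the law of $F$, such that almost surely
\[
\liminf_{n\to\infty}\frac1n\log\bigl\|D(\Phi_n\circ\cdots\circ\Phi_1)(\gamma_1,L'(\Delta_0\gamma))\bigr\|\ge\lambda .
\]
Otherwise the limit exists and is zero.
\end{theorem}

A statement about all pairs of characteristics needs a further hypothesis, because periodic kicks produce characteristics that stay one period apart. We assume that the kicks can create high barriers.

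\begin{assumption}\label{as:two}
For every $R>0$ there are $a_-<-R$ and $a_+>R$ such that, for every $K>0$,
\[
\Pp\Bigl(\min_{|x|\le R}F(x)>\max\{F(a_-),F(a_+)\}+K\Bigr)>0 .
\]
\end{assumption}

The model of~\cite{Bakhtin} is the shot noise
\begin{equation}\label{eq:shot}
F(x)=\sum_i\xi_i\,\varphi\Bigl(\frac{x-x_i}{\kappa_i}\Bigr),
\end{equation}
where $(x_i)$ is a homogeneous Poisson process, $(\xi_i,\kappa_i)$ are i.i.d.\ bounded marks with $\kappa_i>0$, and $\varphi$ has compact support. We call it \emph{smooth} if $\varphi$ is $C^3$, the scales $\kappa_i$ are bounded away from zero, and $F$ is not almost surely zero. Smooth shot noise satisfies both assumptions. To check the second one, take $a_\pm$ far from $[-R,R]$. If the bumps can take negative values, pile them up at $a_\pm$; if not, pile them up over $[-R,R]$. The convolution of white noise with a non-zero smooth compactly supported kernel is another example. There one shifts $F$ by multiples of a compactly supported Cameron--Martin function that is positive on $[-R,R]$.

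The next theorem is our main result.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{as:one} and~\ref{as:two} hold, and let $\lambda>0$ be the constant of Theorem~\ref{thm:exponents}. For every stationary solution, almost surely, any two characteristics $\gamma$ and $\eta$ satisfy
\begin{equation}\label{eq:hyp}
\limsup_{n\to\infty}\frac1n\log|\gamma_n-\eta_n|\le-\lambda .
\end{equation}
\end{theorem}

The convergence cannot hold in the mean. By Lemma~\ref{le:monotone} below, the expected distance between the characteristics starting at $0$ and at $1$ equals $1$ at all times.

A \emph{one-sided minimizer} is a sequence $(\gamma_k)_{k\ge n}$ each of whose finite segments minimizes the action
\[
A_{l,m}(\gamma)=\sum_{k=l}^{m-1}\bigl[L(\Delta_k\gamma)+F_{k+1}(\gamma_{k+1})\bigr]
\]
among the paths with the same endpoints. It has slope $v$ if $\gamma_k/k\to v$. Theorem~\ref{thm:main} answers the question left open in~\cite{Bakhtin}.

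\begin{corollary}\label{cor:burgers}
Consider the Burgers equation with smooth shot noise. For every $v\in\Rr$, almost surely, any two one-sided minimizers with slope $v$ satisfy~\eqref{eq:hyp}.
\end{corollary}

Hyperbolicity also yields uniqueness of stationary solutions. Existence holds under Assumption~\ref{as:one} alone.

\begin{theorem}\label{thm:unique}
Suppose that Assumptions~\ref{as:one} and~\ref{as:two} hold. For every $b\in\Rr$ there is a stationary solution with mean $b$. The functions $\psi_n$ are unique, and $\psi_n$ is a measurable function of $(F_k)_{k>n}$.
\end{theorem}

For the quadratic flux, existence and uniqueness are due to Bakhtin~\cite{Bakhtin}, and with viscosity to Bakhtin and Li~\cite{BakhtinLi} and to Dunlap, Graham and Ryzhik~\cite{DGR}. These proofs use Galilean invariance, which is lost for other fluxes. For viscous equations with a general flux, invariant measures were studied in~\cite{DDGLR}. We are not aware of an earlier proof of Theorem~\ref{thm:main} for any smooth non-periodic forcing on the line, or of Theorem~\ref{thm:unique} for non-quadratic $H$. We do not treat forcing that is white in time, or higher dimensions.

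The proof of Theorem~\ref{thm:main} has three steps. The first is a quantitative invariance principle. Each characteristic carries a positive Jacobi field. If this field did not decay exponentially, minimizing orbits would be visible from Lebesgue-typical points with a probability that is not exponentially small. Seen from such a point, however, the curvatures of successive kicks are independent, and a run of elliptic steps destroys minimality. In the second step we translate all the kicks beyond a given time. This is an additive noise which leaves the law unchanged, and it shows that a characteristic is a non-degenerate minimum of the action, uniformly in time. Together, the two steps give a neighborhood of definite size, at infinitely many times, in which all characteristics are attracted. In the third step, barriers and a counting argument show that there is only one basin of attraction.

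Several ingredients have precedents. Destroying minimality with fresh randomness is the idea of LaGatta and Wehr~\cite{LaGattaWehr}. Non-degeneracy of a randomly perturbed minimum is used on tori by Khanin and Zhang~\cite{KhaninZhang}. The counting argument follows Licea and Newman~\cite{LiceaNewman} and Bakhtin~\cite{Bakhtin}. In the existence proof, the weak limits are in the manner of Damron and Hanson~\cite{DamronHanson}, and the shear estimate is that of Bakhtin and Dow~\cite{BakhtinDow}. Uniqueness is deduced from an ordering of solutions, as in~\cite{DGR}.

Section~\ref{sec:prelim} collects basic facts about characteristics. Section~\ref{sec:invariance} contains the invariance principle and the proof of Theorem~\ref{thm:exponents}. The non-degeneracy estimate is obtained in Section~\ref{sec:noise}. Theorem~\ref{thm:main} and Corollary~\ref{cor:burgers} are proved in Section~\ref{sec:hyperbolicity}, and Theorem~\ref{thm:unique} in Section~\ref{sec:unique}.

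\section{Stationary solutions and their characteristics}
\label{sec:prelim}

Assumption~\ref{as:one} is in force throughout. It implies that $F_n(x)=o(|x|)$ almost surely, so all the minima below are attained. Constants $c,C>0$ may depend on $L$, $b$ and the law of $F$, and may change from line to line.

Fix a stationary solution and put $V_n=F_n+\Psi_n$. Let $T_n(x)$ be the largest minimizer in~\eqref{eq:LO}, and let $\gamma^{n,x}$ be the characteristic starting at $(n,x)$ that is obtained by iterating the maps $T_k$.

\subsection{Minimizers}

By~\eqref{eq:LO}, every path satisfies $A_{l,m}(\gamma)\ge\Psi_l(\gamma_l)-\Psi_m(\gamma_m)$, with equality for characteristics. Hence characteristics are one-sided minimizers. After its starting time, a one-sided minimizer satisfies the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
L'(\Delta_k\gamma)-L'(\Delta_{k-1}\gamma)=F_k'(\gamma_k).
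\end{equation}
In particular, two consecutive points determine the whole sequence.

\begin{lemma}\label{le:order}
\leavevmode
\begin{enumerate}
\item If $\gamma$ and $\eta$ are characteristics and $\gamma_k<\eta_k$, then $\gamma_{k+1}<\eta_{k+1}$.
\item If $\gamma$ and $\eta$ are one-sided minimizers, $i<j$, $\eta_i\le\gamma_i$ and $\eta_j>\gamma_j$, then $\eta_k>\gamma_k$ for all $k\ge j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Strict convexity of $L$ gives $\gamma_{k+1}\le\eta_{k+1}$. If equality holds, then $(\eta_k,\gamma_{k+1},\gamma_{k+2},\dots)$ is also a characteristic, and~\eqref{eq:EL} gives $\eta_k=\gamma_k$.

(2) This is Aubry's crossing lemma; see~\cite{Bangert}. If it fails, then $j$ lies in a finite maximal run of times at which $\eta>\gamma$. Exchange the two paths on this run. By convexity the total action does not increase, so the new paths are minimizers as well. They agree with the old ones after the run, which contradicts~\eqref{eq:EL}.
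\end{proof}

Thus $T_n$ is increasing, and the minimizer in~\eqref{eq:LO} is unique for all but countably many $x$. By stationarity, it is almost surely unique for each fixed $x$. The function $\Psi_n$ is locally Lipschitz, and
\begin{equation}\label{eq:gradient}
\Psi_n'(x)=-L'(T_n(x)-x)\quad\text{for a.e. }x.
\end{equation}

\subsection{Stationary monotone maps}

\begin{lemma}\label{le:monotone}
Let $S\colon\Rr\to\Rr$ be a random non-decreasing function such that $S(x)-x$ is a stationary process. Then:
\begin{enumerate}
\item $\Ee[S(1)-S(0)]=1$;
\item $\Pp\bigl(\sup_{t\ne0}|S(t)-S(0)|/|t|>r\bigr)\le C/r$, with an absolute constant $C$;
\item $S'(0)$ exists almost surely, and $\Ee[S'(0)h(S(0))]\le\Ee\,h(0)$ for every measurable process $h\ge0$ that is jointly stationary with $S(x)-x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By stationarity, $S(x)\to\pm\infty$ as $x\to\pm\infty$. So the lengths of the sets $[S(i),S(i+1))\cap[0,1)$, $i\in\Zz$, add up to $1$. Taking expectations and shifting the $i$th term by $-i$ gives (1). Thus $dS$ is a stationary random measure of intensity $1$.

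For (2), restrict the supremum to $|t|\le R$, average over the base point in $[-R,R]$, and apply the Hardy--Littlewood weak-type inequality to the restriction of $dS$ to $[-2R,2R]$. Then let $R\to\infty$.

The derivative exists almost everywhere, hence almost surely at $0$. Monotonicity gives
\[
\sum_{i\in\Zz}\int_i^{i+1}\one_{[0,1)}(S(x))\,h(S(x))\,S'(x)\,dx\le\int_0^1h(y)\,dy .
\]
Taking expectations and shifting the $i$th term by $-i$ gives (3).
\end{proof}

\subsection{Moment bounds}

Set $M_k(x)=1+\|F_k\|_{C^3([x-1,x+1])}$.

\begin{lemma}\label{le:paths}
There are random variables $Y_n\ge0$ with $\Ee Y_n\le C$ such that every path $\zeta$ with $\zeta_0=0$ satisfies
\begin{align}
\sum_{k=1}^nM_k(\zeta_k)&\le Cn+C\sum_{k<n}|\Delta_k\zeta|+Y_n,\label{eq:animal}\\
A_{0,n}(\zeta)&\ge c\sum_{k<n}(\Delta_k\zeta)^2-Cn-Y_n.\label{eq:coercive}
\end{align}
\end{lemma}

\begin{proof}
Let $\widehat M_k(i)=1+\|F_k\|_{C^3([i-1,i+2])}$. It has a finite exponential moment of some order $\alpha'>0$. By independence in $k$, the sum
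\[
Z_n=\sum_{i_1,\dots,i_n\in\Zz}\exp\Bigl(\alpha'\sum_{k=1}^n\widehat M_k(i_k)-\sum_{k=1}^n|i_k-i_{k-1}|\Bigr),\qquad i_0=0,
\]
has expectation $C_0^n$ for some constant $C_0$. Put $Y_n=\log^+(Z_n/C_0^n)/\alpha'$. The term with $i_k=\lfloor\zeta_k\rfloor$ gives~\eqref{eq:animal}. Since $L(s)\ge s^2/(4\Lambda)-C$, the bound~\eqref{eq:coercive} follows.
\end{proof}

\begin{lemma}\label{le:dissipation}
Let $V$ be a random continuous function with stationary increments and at most linear growth. Let $\Psi(x)=\min_y[L(y-x)+V(y)]$, let $T(x)$ be the largest minimizer, and let $D=V-\Psi+L(0)\ge0$. Then $\Ee\,T(0)^2\le8\Lambda\,\Ee D(0)$.
\end{lemma}

\begin{proof}
Put $s=T(x)-x$ and $S(x)=x+s/2$. We have
\[
V(S(x))\ge\Psi(x)-L(s/2),\qquad \Psi(S(x))\le L(s/2)+\Psi(x)-L(s).
\]
Hence $D(S(x))\ge L(s)+L(0)-2L(s/2)\ge s^2/(4\Lambda)$. Now apply Lemma~\ref{le:monotone}(3) with $h=D$, and use $S'\ge1/2$.
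\end{proof}

\begin{proposition}\label{prop:moments}
The characteristic $\gamma=\gamma^{0,0}$ satisfies $\Ee\sum_{k=1}^nM_k(\gamma_k)\le Cn$.
\end{proposition}

\begin{proof}
The variables $D_k=V_{k+1}(0)-\Psi_k(0)+L(0)\ge0$ form a stationary sequence, and
\begin{equation}\label{eq:sumD}
\sum_{k<n}D_k=nL(0)+\sum_{k=1}^nF_k(0)-A_{0,n}(\gamma)-\psi_n(\gamma_n).
\end{equation}
The variable $W_n=\sup_y\bigl(|\psi_n(y)|-(|b|+1)|y|\bigr)$ is finite, and its law does not depend on $n$. By~\eqref{eq:coercive}, the right-hand side of~\eqref{eq:sumD} is at most $Cn+\sum_{k\le n}F_k(0)+Y_n+W_n$. So the Birkhoff limit of $(D_k)$ is almost surely at most $C$, and $\Ee D_0\le C$.

Lemma~\ref{le:dissipation} and~\eqref{eq:gradient} now give $\Ee\,\psi_n'(0)^2\le C$. By the $L^2$ maximal ergodic inequality, $|\psi_n(y)|\le W_n^*|y|$ for all $y$, where $\Ee(W_n^*)^2\le C$. Since~\eqref{eq:sumD} is non-negative, the sum $Q=\sum_{k<n}(\Delta_k\gamma)^2$ satisfies
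\[
cQ\le Cn+\sum_{k=1}^nF_k(0)+Y_n+W_n^*\sqrt{nQ}.
\]
Hence $\Ee Q\le Cn$, and~\eqref{eq:animal} completes the proof.
\end{proof}

\section{An invariance principle for characteristics}
\label{sec:invariance}

\subsection{The Jacobi field}

Let $\gamma=\gamma^{0,0}$. By Lemma~\ref{le:monotone}, the derivatives
\[
J_k=\frac{d}{dx}\Big|_{x=0}\gamma^{0,x}_k\ \ge0
\]
exist almost surely, and $J_0=1$. Put $a_k=L''(\Delta_k\gamma)$. Differentiating~\eqref{eq:EL} gives
\begin{equation}\label{eq:jacobi}
a_k(J_{k+1}-J_k)-a_{k-1}(J_k-J_{k-1})=F_k''(\gamma_k)J_k,\qquad k\ge1 .
\end{equation}
Since $J_{k+1}\ge0$, it follows that
\begin{equation}\label{eq:backJ}
J_{k-1}\le3\Lambda^2M_k(\gamma_k)\,J_k .
\end{equation}
In particular, $J_k>0$ for all $k$.

Fix $n\geq1$. For every $y\in\Rr$, let $(y_k)_{0\le k\le n+1}$ be the solution of~\eqref{eq:EL} with $y_n=y$ and $y_{n+1}=T_n(y)$. This sequence need not be a minimizer. For $y=\gamma_n$ it coincides with $\gamma$.

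The next proposition is what we call the invariance principle. It says that the curvatures seen by $\gamma$ can deviate from independence only at the price of a small $J_n$.

\begin{proposition}\label{prop:invariance}
Let $\theta_1,\dots,\theta_n$ be independent copies of $F''(0)$. For every Borel set $B\subset\Rr^n$,
\[
\Ee\bigl[J_n\,\one_B\bigl(F_1''(\gamma_1),\dots,F_n''(\gamma_n)\bigr)\bigr]\le\Pp\bigl((\theta_1,\dots,\theta_n)\in B\bigr).
\]
\end{proposition}

\begin{proof}
Let $h(y)=\one_B(F_1''(y_1),\dots,F_n''(y_n))$. Lemma~\ref{le:monotone}(3), applied to $S(x)=\gamma^{0,x}_n$, bounds the left-hand side by $\Ee\,h(0)$.

Now take $y=0$. The points $y_n$ and $y_{n+1}$ are $\GG_n$-measurable, and $y_{k-1}$ is determined by $y_k$, $y_{k+1}$ and $F_k$. By downward induction, $y_k$ is $\GG_k$-measurable. The kick $F_k$ is stationary and independent of $\GG_k$. Therefore $F_k''(y_k)$ has the law of $F''(0)$ and is independent of $\GG_k$. It is also $\GG_{k-1}$-measurable. So the variables $F_k''(y_k)$ are independent, and $\Ee\,h(0)$ equals the right-hand side.
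\end{proof}

\subsection{Vanishing exponents and constant potentials}

\begin{proposition}\label{prop:decay}
Suppose that $F$ is not almost surely constant. There is $\lambda>0$, depending only on $\Lambda$ and on the law of $F$, such that almost surely $J_n\le e^{-\lambda n}$ for all large $n$.
\end{proposition}

\begin{proof}
By stationarity, $\Ee F''(0)=0$. If $F''(0)=0$ almost surely, then $F$ is affine, hence constant. So there is $\varepsilon>0$ with $p=\Pp(F''(0)\le-\varepsilon)\in(0,1)$. Fix an integer $\ell>2\Lambda/\varepsilon$.

Since $\gamma$ is a minimizer,
\[
\sum_k\bigl[a_k(\xi_{k+1}-\xi_k)^2+F_k''(\gamma_k)\xi_k^2\bigr]\ge0
\]
for every finitely supported sequence $(\xi_k)_{k\ge0}$ with $\xi_0=0$. Taking for $\xi$ the indicator of $\ell$ consecutive times, we see that $F_k''(\gamma_k)\le-\varepsilon$ cannot hold at all of them. Let $B$ be the set of vectors without $\ell$ consecutive coordinates that are at most $-\varepsilon$. Proposition~\ref{prop:invariance} gives
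\[
\Ee J_n\le(1-p^\ell)^{\lfloor n/\ell\rfloor}.
\]
By the Borel--Cantelli lemma, any positive $\lambda<-\ell^{-1}\log(1-p^\ell)$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
By~\eqref{eq:jacobi}, the derivative in the statement sends the non-zero vector $(J_1,a_0(J_1-J_0))$ to $(J_{n+1},a_n(J_{n+1}-J_n))$. If $F$ is not almost surely constant, the latter is $O(e^{-\lambda n})$. A $2\times2$ matrix of determinant $1$ has the same norm as its inverse, so the first claim follows. If $F$ is constant, each $\Phi_k$ is the same shear, and the derivatives grow linearly.
\end{proof}

\section{Additive noise and non-degeneracy of the minimum}
\label{sec:noise}

We keep the notation $\gamma=\gamma^{0,0}$. Let $\zeta$ be a path with $\zeta_0=0$ which is a characteristic from some time $l$ on. Its \emph{excess} is
\[
\operatorname{ex}(\zeta)=A_{0,l}(\zeta)+\Psi_l(\zeta_l)-\Psi_0(0)\ge0 .
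\]
This quantity does not change if $l$ is replaced by a later time. We show that a path with small excess has nearly the same increments as $\gamma$.

\begin{proposition}\label{prop:margin}
There are random variables $N_n\ge1$, $n\geq1$, with $\Pp(N_n>r)\le C/r$ uniformly in $n$, such that almost surely every such path $\zeta$ satisfies
\[
(\Delta_n\zeta-\Delta_n\gamma)^2\le4\Lambda N_n\operatorname{ex}(\zeta)\qquad\text{for all }n\ge1 .
\]
\end{proposition}

\begin{proof}
Let $U(x)$ be the minimum of $A_{0,n}$ over the paths from $(0,0)$ to $(n,x)$. By~\eqref{eq:coercive}, it grows quadratically. Define
\[
\Theta(s)=\min_x\bigl[U(x)+V_{n+1}(x+s)\bigr].
\]
The minimum of $\Theta+L$ is $\Psi_0(0)$, and
\begin{equation}\label{eq:theta}
\operatorname{ex}(\zeta)\ge\Theta(\Delta_n\zeta)+L(\Delta_n\zeta)-\Psi_0(0).
\end{equation}

For $t\in\Rr$, let $s(t)$ be the largest minimizer of $s\mapsto\Theta(s)+L(s+t)$. By strict convexity of $L$, the function $s(t)$ is non-increasing. The number $s(t)+t$ is the largest optimal increment $y-x$ in the translated problem
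\[
\min_{x,y}\bigl[U(x)+L(y-x)+V_{n+1}(y-t)\bigr].
\]
The function $U$ depends only on $F_1,\dots,F_n$. The increments of $V_{n+1}$ are stationary and $\GG_n$-measurable, hence independent of $U$. Therefore $s(t)+t$ is a stationary process in $t$. By Lemma~\ref{le:monotone}(2), applied to $S=-s$, the variable
\[
N_n=\max\Bigl\{1,\ \sup_{t\ne0}\frac{|s(t)-s(0)|}{|t|}\Bigr\}
\]
has the required tail.

Let $\sigma\in\Rr$. The two inequalities
\[
\Theta(\sigma)+L(\sigma+t)\ge\Theta(s(t))+L(s(t)+t),\qquad \Theta(s(t))+L(s(t))\ge\Psi_0(0)
\]
imply that
\[
\Theta(\sigma)+L(\sigma)-\Psi_0(0)\ge\int_t^0\bigl[L'(\sigma+r)-L'(s(t)+r)\bigr]\,dr .
\]
Choose $t=(s(0)-\sigma)/(2N_n)$. Then $s(t)$ lies between $s(0)$ and the midpoint of $s(0)$ and $\sigma$. Since $L''\ge\Lambda^{-1}$, the integral is at least $(\sigma-s(0))^2/(4\Lambda N_n)$. Taking $\zeta=\gamma$ in~\eqref{eq:theta} shows that $s(0)=\Delta_n\gamma$. The proposition now follows from~\eqref{eq:theta}.
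\end{proof}

\begin{corollary}\label{cor:growth}
Almost surely the following holds. Let $l\ge1$, let $\eta$ be a characteristic starting at time $l-1$ or earlier, and put $d_k=\eta_k-\gamma_k$. Then
\[
|d_{k+1}-d_k|\le2\Lambda\sqrt{N_k\,|d_{l-1}d_l|}\qquad\text{for all }k\ge l .
\]
\end{corollary}

\begin{proof}
Let $\zeta$ follow $\gamma$ up to time $l-1$, and $\eta$ from time $l$ on. Then
\[
\operatorname{ex}(\zeta)=L(\eta_l-\gamma_{l-1})-L(\gamma_l-\gamma_{l-1})+V_l(\eta_l)-V_l(\gamma_l).
\]
Since $\eta$ is a characteristic, $V_l(\eta_l)-V_l(\gamma_l)\le L(\gamma_l-\eta_{l-1})-L(\eta_l-\eta_{l-1})$. With $s=\Delta_{l-1}\gamma$, we obtain
\[
\operatorname{ex}(\zeta)\le L(s+d_l)-L(s)+L(s-d_{l-1})-L(s+d_l-d_{l-1})\le\Lambda|d_{l-1}d_l| .
\]
Now apply Proposition~\ref{prop:margin}.
\end{proof}

\section{Hyperbolicity}
\label{sec:hyperbolicity}

In this section Assumption~\ref{as:two} also holds. In particular, $F$ is not almost surely constant. We write $\gamma\sim\eta$ if two characteristics satisfy~\eqref{eq:hyp}. This is an equivalence relation. By Lemma~\ref{le:order}(1), a characteristic lying between two equivalent ones is equivalent to both.

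\subsection{Good times}

Let $\gamma=\gamma^{0,0}$ and $m_k=M_k(\gamma_k)+\sqrt{N_k}$. Propositions~\ref{prop:moments} and~\ref{prop:margin} give
\begin{equation}\label{eq:meanm}
\Ee\sum_{k=1}^nm_k\le Cn .
\end{equation}

\begin{defn}
A time $j\ge1$ is \emph{$K$-good} for $\gamma$ if
\[
J_k\le J_je^{-\lambda(k-j)/2}\quad\text{and}\quad m_k\le K(1+k-j)^3\qquad\text{for all }k\ge j .
\]
Good times for $\gamma^{n,x}$ are defined by shifting.
\end{defn}

The following is a version of Pliss's lemma~\cite{Pliss}.

\begin{lemma}\label{le:pliss}
For every event $E$ of positive probability there is $K$ such that
\[
\sum_{j\ge1}\Pp\bigl(E\cap\{j\text{ is }K\text{-good}\}\bigr)=\infty .
\]
\end{lemma}

\begin{proof}
Let $S_k=\log J_k+\lambda k/2$ and $R_j=\max_{k\ge j}S_k$. Let $\Pi$ be the set of $j\geq0$ with $R_j=S_j$. These are the times that satisfy the first condition of the definition. If $R_j>R_{j+1}$, then $j\in\Pi$, and by~\eqref{eq:backJ},
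\[
R_j-R_{j+1}\le S_j-S_{j+1}\le\log(3\Lambda^2m_{j+1}).
\]
We have $R_0\ge0$, and by Proposition~\ref{prop:decay}, $R_n\le-\lambda n/2$ for all large $n$. Hence, for large $n$,
\[
\Ee\Bigl[\one_E\sum_{j\in\Pi,\ j<n}\log(3\Lambda^2m_{j+1})\Bigr]\ge\frac{\lambda n}4\,\Pp(E).
\]
The Cauchy--Schwarz inequality and~\eqref{eq:meanm} give
\[
\Ee\bigl[\one_E\,\#(\Pi\cap[0,n))\bigr]\ge c\,\Pp(E)^2\,n .
\]
On the other hand, the expected number of times $1\le j\le n$ that violate the second condition is at most
\[
\sum_{s\ge0}\sum_{j=1}^n\frac{\Ee\,m_{j+s}}{K(1+s)^3}\le\sum_{s\ge0}\frac{C(n+s)}{K(1+s)^3}\le\frac{Cn}K .
\]
It suffices to take $K$ large.
\end{proof}

\subsection{Local attraction}

\begin{proposition}\label{prop:local}
For every $K$ there is a non-random $\delta>0$ such that almost surely the following holds. If $j$ is $K$-good for $\gamma$, and $\eta$ is a characteristic starting before time $j$ with $|\eta_j-\gamma_j|\le\delta$, then $\eta\sim\gamma$.
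\end{proposition}

\begin{proof}
By Lemma~\ref{le:order}(1), the differences $\eta_k-\gamma_k$, $k\ge j-1$, do not change sign. We assume that $d_k=\eta_k-\gamma_k\ge0$; the other case is symmetric. Rescale $J$ so that $J_j=1$. We write $P_k$ for any quantity of the form $C(1+k-j)^q$, where $C$ and $q$ depend only on $K$ and $L$.

Let $l\ge j$ be such that $d_l\le1$. Subtract the equations~\eqref{eq:EL} for $\eta$ and $\gamma$ at time $l$. Since $d_{l+1}\ge0$, we obtain $d_{l-1}\le3\Lambda^2m_ld_l$, as in~\eqref{eq:backJ}. Corollary~\ref{cor:growth} then gives
\begin{equation}\label{eq:poly}
|d_{k+1}-d_k|\le P_kd_l\quad\text{and}\quad d_k\le P_kd_l\qquad\text{for all }k\ge l .
\end{equation}
Consider the error in the linearized equation,
\[
r_k=a_k(d_{k+1}-d_k)-a_{k-1}(d_k-d_{k-1})-F_k''(\gamma_k)d_k .
\]
We claim that
\begin{equation}\label{eq:error}
|r_k|\le P_kd_l^2\qquad\text{for all }k>l .
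\end{equation}
If $d_k\le1$, then~\eqref{eq:EL} and Taylor's formula give
\[
|r_k|\le C(d_{k+1}-d_k)^2+C(d_k-d_{k-1})^2+m_kd_k^2,
\]
and~\eqref{eq:error} follows from~\eqref{eq:poly}. If $d_k>1$, then~\eqref{eq:poly} gives both $|r_k|\le P_kd_l$ and $1\le P_kd_l$, and~\eqref{eq:error} follows again.

By~\eqref{eq:jacobi}, the Wronskian $w_k=a_k(J_kd_{k+1}-J_{k+1}d_k)$ satisfies $w_k-w_{k-1}=J_kr_k$. Moreover $w_k\to0$, because $J$ decays exponentially while $d$ grows at most polynomially. Therefore
\[
|w_l|\le d_l^2\sum_{k>l}P_kJ_k .
\]
Put $z_k=d_k/J_k$. Then $z_{l+1}-z_l=w_l/(a_lJ_lJ_{l+1})$. Using~\eqref{eq:backJ} to bound $J_l/J_{l+1}$, we obtain
\[
|z_{l+1}-z_l|\le\varepsilon_lz_l^2,\qquad \varepsilon_l=\sum_{k>l}P_ke^{-\lambda(k-j)/2}.
\]
The sum $C_K=\sum_{l\ge j}\varepsilon_l$ is finite and does not depend on $j$.

Let $\delta=\min\{1/2,1/(4C_K)\}$, and suppose that $z_j=d_j\le\delta$. If $z_k\le2\delta$ for $j\le k\le l$, then $d_k\le1$ for these $k$, and so
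\[
z_{l+1}\le\delta+4\delta^2C_K\le2\delta .
\]
By induction, $d_k\le2\delta J_k$ for all $k\ge j$. Proposition~\ref{prop:decay} gives $\eta\sim\gamma$.
\end{proof}

\subsection{Global attraction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to show that $\gamma^{0,0}\sim\gamma^{0,1}$ almost surely. Indeed, by stationarity all the characteristics $\gamma^{n,i}$ with $i\in\Zz$ and the same $n$ are then equivalent. Any two characteristics lie between two of these, for some $n$.

Suppose that $\gamma^{0,0}\not\sim\gamma^{0,1}$ with positive probability. By Poincar\'e recurrence, almost surely on this event there is also an integer $i<0$ with $\gamma^{0,i}\not\sim\gamma^{0,i+1}$. So there is $R>0$ for which the event
\[
E_0=\{\gamma^{0,-R}\not\sim\gamma^{0,0}\ \text{ and }\ \gamma^{0,R}\not\sim\gamma^{0,0}\}\in\GG_0
\]
has positive probability. Call the point $(n,x)$ \emph{new} if neither of $\gamma^{n,x\pm R}$ is equivalent to $\gamma^{n,x}$, and the range of $T_{n-1}$ does not meet $[x-R,x+R]$.

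We first show that $(0,0)$ is new with positive probability. Take $a_\pm$ from Assumption~\ref{as:two}. There is a constant $C_1$ such that
\[
\min\{L(a_--x),L(a_+-x)\}\le L(y-x)+C_1\qquad\text{for all }x\in\Rr,\ |y|\le R .
\]
Indeed, by convexity this holds with $C_1=0$ when $|x|$ is large. Choose $C_2$ so that, with positive probability, $E_0$ holds and the oscillation of $\Psi_0$ on $[a_-,a_+]$ is at most $C_2$. This event belongs to $\GG_0$, so it is independent of $F_0$. With positive probability we therefore also have
\[
\min_{|y|\le R}F_0(y)>\max\{F_0(a_-),F_0(a_+)\}+C_1+C_2 .
\]
In that case no point $y\in[-R,R]$ minimizes $L(y-x)+V_0(y)$ for any $x$, and $(0,0)$ is new.

Next, distinct new points of $\Zz\times R\Zz$ have inequivalent characteristics. To see this, let $(n,x)$ be new, and let $(n',x')$ be another point of this lattice with $n'\le n$. At time $n$, the characteristic $\gamma^{n',x'}$ is at distance at least $R$ from $x$. Thus one of $\gamma^{n,x\pm R}$ lies between it and $\gamma^{n,x}$, and so $\gamma^{n',x'}\not\sim\gamma^{n,x}$.

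Let $K$ be given by Lemma~\ref{le:pliss} for the event that $(0,0)$ is new, and let $\delta$ be given by Proposition~\ref{prop:local}. For $n\ge1$, let $\mathcal N_n$ be the set of new points $(k,x)\in\{0,\dots,n-1\}\times R\Zz$ such that $n$ is $K$-good for $\gamma^{k,x}$ and $\gamma^{k,x}_n\in[0,R)$. By Proposition~\ref{prop:local}, the corresponding positions $\gamma_n^{k,x}$ are more than $\delta$ apart. Hence $\#\mathcal N_n\le R/\delta+1$. On the other hand, shifting each $(k,x)$ to the origin and summing over $x$ gives
\[
\Ee\,\#\mathcal N_n=\sum_{j=1}^n\Pp\bigl((0,0)\text{ is new and }j\text{ is }K\text{-good for }\gamma^{0,0}\bigr).
\]
By Lemma~\ref{le:pliss}, this tends to infinity, which is a contradiction.
\end{proof}

\subsection{The Burgers equation with shot noise}

We use the following results of Bakhtin~\cite{Bakhtin}, rewritten in our direction of time. Let $L(s)=s^2/2$, let $F$ be given by~\eqref{eq:shot}, and fix $v\in\Rr$. Almost surely, a one-sided minimizer with slope $v$ starts at every point $(n,x)$, and it is unique for all but countably many points. Moreover, there is a stationary solution with mean $-v$ whose characteristics from the points of uniqueness are these minimizers.

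\begin{proof}[Proof of Corollary~\ref{cor:burgers}]
Let $\eta$ be any one-sided minimizer with slope $v$, starting at time $n$. Choose a point of uniqueness $x>\eta_n$, and let $\gamma$ be the minimizer with slope $v$ from $(n,x)$. Let $\gamma^i$ be a minimizer from $(n,x)$ with slope $v+1/i$. By Lemma~\ref{le:order}(2) and a comparison of slopes,
\[
\eta\le\gamma^i\quad\text{and}\quad\gamma\le\gamma^{i+1}\le\gamma^i\qquad\text{at all times.}
\]
The limit of the $\gamma^i$ is a minimizer with slope $v$, so it equals $\gamma$. Thus $\eta\le\gamma$. In the same way, $\eta$ is bounded below by a characteristic. Theorem~\ref{thm:main} completes the proof.
\end{proof}

\section{Existence and uniqueness of stationary solutions}
\label{sec:unique}

Theorem~\ref{thm:unique} is the combination of Propositions~\ref{prop:uniqueness} and~\ref{prop:existence} below.

\subsection{Uniqueness}

\begin{proposition}\label{prop:uniqueness}
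Under Assumptions~\ref{as:one} and~\ref{as:two}, any two stationary solutions with the same mean have the same functions $\psi_n$, and $\psi_n$ is a measurable function of $(F_k)_{k>n}$.
\end{proposition}

\begin{proof}
Couple two solutions $\Psi$ and $\widetilde\Psi$ so that they are conditionally independent given the forcing. The coupling is stationary. Let $X$ be the set of points $x$ at which the minimizers $T_0(x)$ and $\widetilde T_0(x)$ are both unique. Its complement is countable.

We claim that $\widetilde T_0-T_0$ does not take both signs on $X$. Suppose that $\widetilde T_0(x)>T_0(x)$ and $\widetilde T_0(y)<T_0(y)$, with $x,y\in X$. Let $\gamma,\widetilde\gamma$ be the characteristics of the two solutions from $(0,x)$, and let $\eta,\widetilde\eta$ be those from $(0,y)$. By Lemma~\ref{le:order}(2), $\widetilde\gamma_n>\gamma_n$ and $\widetilde\eta_n<\eta_n$ for all $n\ge1$. Theorem~\ref{thm:main}, applied to each solution, gives
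\[
0<d_n:=\widetilde\gamma_n-\gamma_n\le|\widetilde\gamma_n-\widetilde\eta_n|+|\eta_n-\gamma_n|\longrightarrow0 .
\]

For $n\ge2$, let $\zeta$ be the path $\widetilde\gamma|_{[0,n]}$ with its last point replaced by $\gamma_n$. Let $\widetilde\zeta$ be $\gamma|_{[0,n]}$ with its last point replaced by $\widetilde\gamma_n$. Then
\[
A_{0,n}(\zeta)+A_{0,n}(\widetilde\zeta)\le A_{0,n}(\gamma)+A_{0,n}(\widetilde\gamma)+\Lambda d_{n-1}d_n .
\]
Also $A_{0,n}(\widetilde\zeta)\ge A_{0,n}(\widetilde\gamma)$, because $\widetilde\gamma$ is a minimizer. Hence
\[
L(\widetilde\gamma_1-x)+V_1(\widetilde\gamma_1)\le A_{0,n}(\zeta)+\Psi_n(\gamma_n)\le\Psi_0(x)+\Lambda d_{n-1}d_n .
\]
Letting $n\to\infty$, we see that $\widetilde T_0(x)$ is a second minimizer for $\Psi_0(x)$. This contradicts $x\in X$ and proves the claim.

By~\eqref{eq:gradient}, the function $\widetilde\psi_0-\psi_0$ is monotone. The absolute value of its derivative is therefore a stationary process with spatial average zero, so it vanishes. Thus $\widetilde\psi_n=\psi_n$ for all $n$.

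Applying this to two conditionally independent copies of one solution shows that $\psi_n$ is a function of the forcing. By property (2) of Definition~\ref{def:solution}, it depends only on $(F_k)_{k>n}$.
\end{proof}

\subsection{Existence}

Define
\[
G_n(b)=\Ee\min_{\zeta:\ \zeta_0=0}\bigl[A_{0,n}(\zeta)+b\,\zeta_n\bigr],\qquad G_0=0 .
\]
By~\eqref{eq:coercive} and comparison with the constant path,
\[
-C(1+b^2)n\le G_n(b)\le Cn,
\]
where $C$ does not depend on $b$. In the same way, an optimal path satisfies $\Ee\sum_{k<n}(\Delta_k\zeta)^2\le C(1+b^2)n$. Concatenating optimal paths, and using independence and stationarity, gives $G_{n+m}\le G_n+G_m$. Hence the limit $g(b)=\lim G_n(b)/n$ exists and is finite.

\begin{lemma}\label{le:concave}
For every $b$ there is $\nu\in\Rr$ such that
\[
g(b+h)\le g(b)+\nu h-\frac{h^2}{2\Lambda}\qquad\text{for all }h\in\Rr .
\]
\end{lemma}

\begin{proof}
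Let $\zeta$ be an optimal path for $G_n(b)$. For $s\in\Rr$, the sheared kicks $F_k(\cdot-ks)$ have the same joint law as the original ones. Using the path $\zeta_k+ks$ for the sheared kicks, we obtain
\[
G_n(b+h)\le G_n(b)+h\,\Ee\zeta_n+s\,\Ee\Bigl[nb+\sum_{k<n}L'(\Delta_k\zeta)\Bigr]+nhs+\frac{n\Lambda s^2}2 .
\]
For $h=0$ this holds for all $s$, so the second expectation is zero. Take $s=-h/\Lambda$, divide by $n$, and pass to a subsequence along which the bounded sequence $\Ee\zeta_n/n$ converges.
\end{proof}

\begin{proposition}\label{prop:existence}
Under Assumption~\ref{as:one}, there is a stationary solution with mean $b$ for every $b\in\Rr$.
\end{proposition}

\begin{proof}
Let $\tau$ be uniformly distributed in $\{1,\dots,M\}$ and independent of the forcing. Set $\Psi_n(x)=bx$ for $n\ge\tau$, and define $\Psi_n$ for $n<\tau$ by~\eqref{eq:LO}. Then $\Psi_n(x)-bx$ is stationary in $x$. For $n<\tau$, the variable $D_n=V_{n+1}(0)-\Psi_n(0)+L(0)\ge0$ satisfies
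\[
\Ee[D_n\mid\tau]=L(0)+\Ee F(0)+G_{\tau-n-1}(b)-G_{\tau-n}(b).
\]
The average over $\tau$ telescopes. So, for each fixed $n$,
\begin{equation}\label{eq:cesaro}
\lim_{M\to\infty}\Ee\bigl[D_n\one_{\{n<\tau\}}\bigr]=L(0)+\Ee F(0)-g(b).
\end{equation}
By Lemma~\ref{le:dissipation} and~\eqref{eq:gradient}, the variables $(T_n(x)-x)\one_{\{n<\tau\}}$ and $\psi_n'(x)$ are bounded in $L^2$, uniformly in $x$ and $M$. Consequently, the joint law of the kicks, the functions $\psi_n$, the variables $D_n$, and the points $T_n(x)$ for rational $x$ is tight.

Take a subsequential limit as $M\to\infty$. Properties (1) and (2) of Definition~\ref{def:solution} hold in the limit. The $L^2$ bound gives $\Ee\psi_0(1)=b$ and $\Ee\sup_{[0,1]}|\psi_0|^2<\infty$. By the ergodic theorem, $\psi_n(x)/x\to\beta_n$ as $|x|\to\infty$, where $\beta_n\in L^2$ and $\Ee\beta_n=b$.

Define $\Psi_n=\psi_n+\Psi_n(0)$ in the limit by requiring that
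\[
\Psi_n(0)-\Psi_{n+1}(0)=L(0)+F_{n+1}(0)-D_n .
\]
The inequalities $\Psi_n(x)\le L(y-x)+V_{n+1}(y)$ pass to the limit. So does equality at $y=T_n(x)$, for rational $x$. By continuity, \eqref{eq:LO} holds. Taking $y=x$ and letting $x\to\pm\infty$ shows that $\beta_n=\beta$ does not depend on $n$. It remains to prove that $\beta=b$.

By~\eqref{eq:cesaro} and Fatou's lemma, $\Ee[\Psi_0(0)-\Psi_n(0)]\ge n\,g(b)$. Let $\zeta$ minimize $A_{0,n}(\zeta)+\beta\zeta_n$ among the paths with $\zeta_0=0$. By~\eqref{eq:LO},
\[
\Psi_0(0)-\Psi_n(0)\le A_{0,n}(\zeta)+\psi_n(\zeta_n).
\]
The pair $(\beta,\psi_n)$ is independent of $F_1,\dots,F_n$, and $\Ee[\psi_n(y)\mid\beta]=\beta y$ for every $y$. The right-hand side is integrable by the $L^2$ bounds, and its expectation is therefore $\Ee\,G_n(\beta)$.

Divide by $n$ and use $G_n/n\le C$. Fatou's lemma and Lemma~\ref{le:concave} give
\[
g(b)\le\Ee\,g(\beta)\le g(b)-\frac{\Ee(\beta-b)^2}{2\Lambda}.
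\]
Hence $\beta=b$ almost surely.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AvilaViana}
A.~Avila and M.~Viana.
Extremal Lyapunov exponents: an invariance principle and applications.
\emph{Invent. Math.} 181, 2010.

\bibitem{Bakhtin}
Y.~Bakhtin.
Inviscid Burgers equation with random kick forcing in noncompact setting.
\emph{Electron. J. Probab.} 21, 2016.

\bibitem{BCK}
Y.~Bakhtin, E.~Cator, and K.~Khanin.
Space-time stationary solutions for the Burgers equation.
\emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem{BakhtinDow}
Y.~Bakhtin and D.~Dow.
Differentiability of the shape function for directed polymers in continuous space.
Preprint, 2023.

\bibitem{BakhtinKhanin}
Y.~Bakhtin and K.~Khanin.
On global solutions of the random Hamilton--Jacobi equations and the KPZ problem.
\emph{Nonlinearity} 31, 2018.

\bibitem{BakhtinLi}
Y.~Bakhtin and L.~Li.
Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation.
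\emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{Bangert}
V.~Bangert.
Mather sets for twist maps and geodesics on tori.
In \emph{Dynamics Reported}, vol.~1, 1988.

\bibitem{BoritchevKhanin}
A.~Boritchev and K.~Khanin.
On the hyperbolicity of minimizers for 1D random Lagrangian systems.
\emph{Nonlinearity} 26, 2013.

\bibitem{DamronHanson}
M.~Damron and J.~Hanson.
Busemann functions and infinite geodesics in two-dimensional first-passage percolation.
\emph{Comm. Math. Phys.} 325, 2014.

\bibitem{DLG}
G.~Del Magno, J.~Lopes Dias, and J.~P. Gaiv\~ao.
Lyapunov exponents and rigidity in random billiards and standard maps.
arXiv:2601.08814, 2026.

\bibitem{DDGLR}
T.~D. Drivas, A.~Dunlap, C.~Graham, J.~La, and L.~Ryzhik.
Invariant measures for stochastic conservation laws on the line.
\emph{Nonlinearity} 36, 2023.

\bibitem{DGR}
A.~Dunlap, C.~Graham, and L.~Ryzhik.
Stationary solutions to the stochastic Burgers equation on the line.
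\emph{Comm. Math. Phys.} 382, 2021.

\bibitem{EKMS}
W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai.
Invariant measures for Burgers equation with stochastic forcing.
\emph{Ann. of Math.} 151, 2000.

\bibitem{IturriagaKhanin}
R.~Iturriaga and K.~Khanin.
Burgers turbulence and random Lagrangian systems.
\emph{Comm. Math. Phys.} 232, 2003.

\bibitem{KhaninZhang}
K.~Khanin and K.~Zhang.
Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton--Jacobi equation.
\emph{Comm. Math. Phys.} 355, 2017.

\bibitem{LaGattaWehr}
T.~LaGatta and J.~Wehr.
Geodesics of random Riemannian metrics.
\emph{Comm. Math. Phys.} 327, 2014.

\bibitem{Ledrappier}
F.~Ledrappier.
Positivity of the exponent for stationary sequences of matrices.
In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{LiceaNewman}
C.~Licea and C.~M. Newman.
Geodesics in two-dimensional first-passage percolation.
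\emph{Ann. Probab.} 24, 1996.

\bibitem{Pliss}
V.~A. Pliss.
On a conjecture of Smale.
\emph{Differ. Uravn.} 8, 1972.

\end{thebibliography}

\end{document}
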